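\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Non-graphical branch points]{Necks and non-graphical branch points of stable minimal hypersurfaces}
\author{Claude}
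\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a two-sided stable minimal immersed hypersurface in $\R^{n+1}$ whose singular set has locally finite $\cH^{n-2}$-measure, and a point at which some tangent cone is a union of hyperplanes. We prove that the hypersurface is a union of multi-valued $C^{1,\alpha}$ graphs near this point if $n\le3$, and that this is false for every $n\geq4$. The counterexample is a singularity at which necks shrink to a point. The model for these necks is a connected stable minimal hypersurface in $\R^4$ with $24$ planar ends and compact branch set. Consequently the branched sheeting theorem of Wang and Zhang does not extend from normal rank three to normal rank four, and the one-end theorem of Cao, Shen and Zhu fails in the presence of branching. We also show that the generalized Schoen inequality fails in normal rank four.
\end{abstract}

\maketitle
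\tableofcontents

\section{Introduction}

A two-sided minimal hypersurface $M$ immersed in an open subset of $\R^{n+1}$, with unit normal $\nu$ and second fundamental form $A$, is stable if
\begin{equation}\label{eq:stab}
\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2\qquad\text{for all }\phi\in C^1_c(M).
\end{equation}

The regularity theory of stable hypersurfaces rests on sheeting theorems. These assert that a stable hypersurface close to a flat model is a union of graphs. For smooth immersions of low dimension this follows from the curvature estimates of Schoen--Simon--Yau \cite{SSY}. Schoen--Simon \cite{SS} proved it in all dimensions for embedded hypersurfaces with small singular set, and Wickramasekera \cite{W14} for stable varifolds without classical singularities. Minter--Xiao \cite{MX} developed the optimal theory for immersions with $\cH^{n-2}$-null singular set.

Once a singular set of codimension two is allowed, branch points occur \cite{SW07}, and the graphs have to be multi-valued. Wickramasekera \cite{W08} proved a sheeting theorem in multiplicity two; see \cite{SW16,KW,MW} for the finer structure and for related results. Bellettini \cite{B} obtained Lipschitz sheeting near one hyperplane of arbitrary multiplicity.

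Wang--Zhang \cite{WZ} generalized Schoen's differential inequality for the tilt, and with it extended Bellettini's theorem to unions of hyperplanes whose normals span at most three dimensions. They call a singular point a branch point if some tangent cone there is a union of hyperplanes. They proved that the other singular points form a set of dimension at most $n-3$, and that this bound is sharp. Stanbury \cite{St} and Luchese \cite{L2} then showed that the Lipschitz graphs in these theorems are $C^{1,\alpha}$, which makes the branch set estimates of \cite{KMW,L1} applicable.

These results leave open whether the restriction on the normals is needed, and so whether every branch point has a graphical neighborhood. We answer both questions. In normal rank four the sheets can be joined by stable necks, and such necks give rise to singularities that no multi-valued graph describes.

\subsection{Main result}

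We work in the class considered in \cite{B,WZ}.

\begin{definition}
A \emph{branched stable minimal hypersurface} in an open set $U\subset\R^{n+1}$ is a two-sided stable minimal hypersurface $M$ with locally finite area in $U$, which is properly immersed in $U\setminus\Sing M$. Here $\Sing M\subset\overline M$ is relatively closed in $U$ and has locally finite $\cH^{n-2}$-measure. The induced varifold is denoted by $|M|$.
\end{definition}

\begin{definition}
A \emph{hyperplane cone} is a sum $\bC=\sum_iq_i|P_i|$ of finitely many distinct hyperplanes with positive integer multiplicities. We write $\cN(\bC)$ for the set of all unit normals to the $P_i$. The \emph{normal rank} of $\bC$ is the dimension of the span of $\cN(\bC)$.

A point $X\in\Sing M$ is a \emph{branch point} if some tangent cone of $|M|$ at $X$ is a hyperplane cone. It is \emph{graphical} if, near $X$, the varifold $|M|$ is a finite sum of graphs of multi-valued $C^{1,\alpha}$ functions over hyperplanes.
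\end{definition}

At a graphical branch point $X$ the tangent cone $\bC$ is unique, and $\dist(\nu(Y),\cN(\bC))\to0$ as $Y\to X$.

Let $\cR\subset\Sp^3$ consist of the $24$ vectors $\pm e_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$, and put
\[
\bC_0=\sum_{e\in\cR}|e^\perp|.
\]
This is a sum of twelve hyperplanes in $\R^4$, each with multiplicity two. Its normal rank is four. We regard $\R^4$ as a subspace of $\R^{n+1}$ for $n\geq3$.

\begin{theorem}\label{thm:main}
Let $n\geq2$.
\begin{enumerate}
\item[(i)] If $n\le3$, every branch point of a branched stable minimal hypersurface is graphical. In particular the tangent cone at such a point is unique.
\item[(ii)] If $n\geq4$, there is a branched stable minimal hypersurface $M$ in a ball about $0\in\R^{n+1}$ whose unique tangent cone at $0$ is $\bC_0\times\R^{n-3}$, and for which
\[
\limsup_{X\to0}\,\dist(\nu(X),\cR)\geq\tfrac12 .
\]
Thus $0$ is a branch point which is not graphical. When $n=4$, all other singular points of $M$ are graphical branch points.
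\end{enumerate}
\end{theorem}

\begin{remark}
The hypersurface in (ii) lies within distance $O(|X|^2)$ of its tangent cone. So even a decay estimate of optimal order does not imply a graphical description. Its non-graphical branch points form a set of dimension $n-4$. Its singular set has finite $\cH^{n-2}$-measure, so the example does not contradict the compactness conjecture discussed in \cite{B,WZ}, which we do not settle.
\end{remark}

The necks in (ii) are modeled on the following hypersurface.

\begin{theorem}\label{thm:ends}
There is a connected branched stable minimal hypersurface $M$ in $\R^4$ with these properties.
\begin{enumerate}
\item[(i)] $\Sing M$ is compact and consists of graphical branch points.
\item[(ii)] Outside a compact set, $M$ is the union of $24$ embedded ends indexed by $e\in\cR$. The end with index $e$ is a graph over an exterior domain of $e^\perp$, of height $\frac1{10}+O(|X|^{-1})$ in the direction $e$, with gradient tending to zero.
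\end{enumerate}
\end{theorem}

Without branching, a complete two-sided stable minimal hypersurface of dimension at least three has one end \cite{CSZ}, and in $\R^4$ it is flat \cite{CL}. The non-flat stable cone of \cite[Theorem 1.6]{WZ} has a non-branch singularity at its vertex. Theorem \ref{thm:ends} shows that both statements already fail for hypersurfaces having only a compact set of graphical branch points.

The branched sheeting theorem \cite[Theorem 1.9]{WZ} says that a stable hypersurface close to a hyperplane cone of normal rank at most three is a union of multi-valued graphs of small slope. The bound on the rank is optimal.

\begin{corollary}\label{cor:sheet}
For every $n\geq3$ there are branched stable minimal hypersurfaces $M_j$ in $\R^{n+1}$ with $|M_j|\to\bC_0\times\R^{n-3}$, and points $X_j\in M_j$ with $X_j\to0$ and $\dist(\nu(X_j),\cR)\geq\frac12$.
\end{corollary}

The generalized Schoen inequality \cite[Theorem 1.8]{WZ} also stops at rank three. No symmetry is needed for this.

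\begin{theorem}\label{thm:schoen}
Let $n\geq3$, and let $\cN\subset\Sp^3\subset\Sp^n$ be a finite set which meets every open geodesic ball of radius $\frac16$ in $\Sp^3$. There is no function $G$ on $\Sp^n$, smooth off $\cN$ and comparable to $\dist(\cdot,\cN)$, such that $g=G\circ\nu$ satisfies
\[
|A|^2g^2+g\Delta g\geq0\quad\text{on }\{g>0\}
\]
on every properly immersed two-sided minimal hypersurface in $\R^{n+1}$.
\end{theorem}

\subsection{Strategy of the proof}

The hyperplanes $\{X\cdot e=t\}$, $e\in\cR$, bound a regular $24$-cell when $t>0$. Delete the facets of this polytope. What remains of the hyperplanes joins up in pairs along the two-dimensional faces, with a crease along each face. Theorem \ref{thm:ends} is obtained by relaxing these creases. The result is branched over the edges of the polytope.

By symmetry this is a free boundary problem in a convex cone $K\subset\R^4$ with four walls. We solve it as a radial graph between two explicit barriers. The dilates of the solution form a foliation like that of Hardt--Simon \cite{HS}, and they provide a positive Jacobi field.

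Building branched minimal graphs by symmetry goes back to \cite{SW07}. Reflection in the faces of polytopes was used for this purpose by Franceschini--Mazzeo--Minter \cite{FMM}; see also \cite{TW} for the linear case. Our upper barrier expresses the fact that, from dimension four on, a hyperplane through the vertex of a convex cone can minimize area. For circular cones, stability was proved by Leonardi--Vianello \cite{LV} and minimality by Vianello \cite{V}.

For Theorem \ref{thm:main}(ii) we add a coordinate $s$ and let the offset $t$ vary like $s^2$. The picture resembles Sz\'ekelyhidi's examples with cylindrical tangent cones \cite{Sz}. Here, however, the curvature of the neck need not be bounded near its branch set, and we use no linear theory on the neck.

Instead we observe that, in a narrow cone around each half of the $s$-axis, the hypersurface should be a graph in the $s$-direction. There it solves a Dirichlet problem with a unique solution. Outside these cones it is a graph of small slope in another direction. We match the two descriptions by Schauder's fixed point theorem. For stability, we combine the Jacobi field $\nu\cdot e_s$ inside the cones with Hardy's inequality outside.

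For Theorem \ref{thm:main}(i), the estimate of \cite{WZ} controls the normals on an annulus around the point. A mean value inequality carries this control to all smaller scales.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects known results, states two existence results for Neumann problems, and describes the reflection construction. Section \ref{sec:three} proves Theorems \ref{thm:main}(i) and \ref{thm:schoen}. Section \ref{sec:ends} proves Theorem \ref{thm:ends} and Corollary \ref{cor:sheet}. Section \ref{sec:point} proves Theorem \ref{thm:main}(ii). The appendices contain the proofs of the existence results and of a weighted estimate for the Laplacian.

\section{Preliminaries}\label{sec:prelim}

We use the following notation.
\begin{itemize}
\item Points of $\R^4$ are written $(x,y)\in\R^3\times\R$, and points of $\R^5$ are written $(x,y,s)$. We put $r=|x|$. The unit vectors in the last two directions are $e_y$ and $e_s$.
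\item For a function $u$ we put $W=\sqrt{1+|\nabla u|^2}$ and $\cM_cu=\Div(\nabla u/W)-c/W$. We write $\cM=\cM_0$.
\item $\bn$ is the outer unit normal of a domain.
\end{itemize}

\subsection{Stable minimal hypersurfaces}

Let $M$ be a branched stable minimal hypersurface. There are cutoff functions which vanish near $\Sing M$, tend to $1$ on $M$, and have locally vanishing Dirichlet energy in the limit; see \cite[Section 2.1]{WZ}. Hence $|M|$ is stationary and $|A|$ is locally square integrable. Also, a bounded subharmonic function on $M$ may be tested with functions that do not vanish near $\Sing M$.

\begin{theorem}[{\cite[Theorem 4]{B}, \cite[Theorem 4.3]{WZ}}]\label{thm:tilt}
Let $\cN\subset\Sp^n$ be a finite set with $\cN=-\cN$ whose span has dimension at most three. Let $M_j$ be branched stable minimal hypersurfaces in $B_2$ with uniformly bounded area. If $\int_{M_j}\dist^2(\nu,\cN)\to0$, then $\sup_{M_j\cap B_{1/2}}\dist(\nu,\cN)\to0$.
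\end{theorem}

\begin{theorem}[{\cite[Theorem 5]{B}, \cite[Theorem 1.15]{St}, \cite{L2}}]\label{thm:oneplane}
If $q|P|$ is a tangent cone of $|M|$ at $X$, where $P$ is a hyperplane, then near $X$ the varifold $|M|$ is the graph of a $q$-valued $C^{1,\alpha}$ function over $P$.
\end{theorem}

We also use De Giorgi's regularity theorem \cite{G} in the following form. Suppose an area-minimizing boundary in $B_\rho\times\R$ separates the two ends of this cylinder and lies in a horizontal slab of width $\delta\rho$, with $\delta$ small. Then over $B_{\rho/2}$ it is the graph of a function $v$ with $\rho^{k-1}|D^kv|\le C_k\delta$ for $k\geq1$.

\subsection{The cone $K$ and its unfolding}

Let
\[
K=\{(x,y)\in\R^4:\ x_1,x_2,x_3\geq0,\ \ y\le x_1+x_2+x_3\}.
\]
This is a convex cone containing no line. We call the wall $y=x_1+x_2+x_3$ the \emph{roof}. On the roof, $\bn=\frac12(-1,-1,-1,1)$ and $r\le y\le\sqrt3\,r$. If a hypersurface $y=v(r)$ or $y=v(r,s)$ meets the roof, its upward unit normal satisfies there
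\begin{equation}\label{eq:roof}
\nu\cdot\bn=\frac{r+vv_r}{2r\sqrt{1+|Dv|^2}}.
\end{equation}
On the other three walls, $\nu\cdot\bn=0$ for such a hypersurface.

The vectors $e_1,e_2,e_3$ and the normal of the roof are simple roots of the root system $\cR$, which is of type $D_4$. So the reflections in the walls of $K$ generate a group $\mathfrak G$ of order $192$, which acts transitively on $\cR$. The stabilizer of $e_y$ is the group of the eight sign changes of $x$.

Let $K'\subset\R^n$ be any convex polyhedral cone whose wall reflections generate a finite group $\mathfrak G'$. The \emph{unfolding} $\widetilde S$ of a set $S\subset K'$ is the quotient of $\mathfrak G'\times S$ in which $(\gamma,X)$ is identified with $(\gamma\gamma',X)$ whenever $\gamma'$ is a product of reflections in walls containing $X$. It maps to $\R^n$ by $(\gamma,X)\mapsto\gamma X$.

\subsection{Neumann problems}

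Let $\Omega$ be a convex polyhedron in a Euclidean space or in $\Sp^3$, and let $U\subset\Omega$ be relatively open. A locally Lipschitz function $u$ on $U$ is a \emph{weak subsolution} of $\cM_cu=H$ if
\[
\int_U\Big(\frac{\nabla u\cdot\nabla\phi+c\phi}{W}+H\phi\Big)\le0
\]
for all Lipschitz $\phi\geq0$ with compact support in $U$. The support may meet $\partial\Omega$. So a smooth $u$ is a weak subsolution if $\cM_cu\geq H$ and $\partial_\bn u\le0$ on $\partial\Omega$. Weak supersolutions and weak solutions are defined accordingly. In particular, a weak solution always satisfies the Neumann condition.

The next two propositions are proved in Appendix \ref{app:neumann}.

\begin{proposition}\label{prop:neumann}
Let $\Omega$ be a compact convex polytope, either in $\R^4$ with $c=0$, or in an open hemisphere of $\Sp^3$ with $c=3$. Let $\lambda>0$ and $g$ be smooth functions, and put $H(X,u)=\lambda(X)(u-g(X))$. Then $\cM_cu=H$ has a Lipschitz weak solution in $\Omega$ with the following properties.
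\begin{enumerate}
\item[(i)] It lies above every Lipschitz weak subsolution in $\Omega$ and below every Lipschitz weak supersolution in $\Omega$.
\item[(ii)] Let $X_0$ be an interior point of $\Omega$ and let $\rho\le1$. If $|u|<m$ and $|H|+|\nabla_XH|<1$ along $u$ on $\Omega\cap\overline B_\rho(X_0)$, then $|\nabla u(X_0)|\le C(m,\rho)$.
\end{enumerate}
\end{proposition}

For small $\eps>0$ put
\[
D=\{4\eps r^2\le y\le\eps\}\subset\R^4,\qquad U_D=K\cap\operatorname{int}D.
\]
Let $\partial'U_D$ be the set of points of $K\cap\partial D$ which are not on the roof.

\begin{proposition}\label{prop:dirichlet}
For every continuous function $g$ on $D$ there is a weak solution of $\cM u=0$ in $U_D$ which extends continuously by $g$ to $\partial'U_D$. If $u_1$ is a weak subsolution and $u_2$ a weak supersolution in $U_D$, both continuous up to $\partial'U_D$, and $u_1\le u_2$ on $\partial'U_D$, then $u_1\le u_2$ in $U_D$.
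\end{proposition}

\begin{lemma}\label{lem:unfold}
Let $n\geq3$, let $K'\subset\R^n$ be as above, and let $u$ be a Lipschitz weak solution of $\cM u=0$ in $K'\cap B_1$. Then the unfolding of the graph of $u$ is, over $B_{1/2}$, the graph of a multi-valued $C^{1,\alpha}$ function. It is a smooth minimal immersion off the faces of codimension two.
\end{lemma}

\begin{proof}
Even reflection in a wall preserves weak solutions, and Lipschitz weak solutions are smooth in the interior. Hence $u$ lifts to a function $\tilde u$ on $\widetilde{K'}$ which is a smooth solution off the faces of codimension two. We use the flat coordinates given by the map $\widetilde{K'}\to\R^n$.

Each $D_k\tilde u$ is a bounded solution of the linearized equation, which is symmetric, uniformly elliptic and in divergence form. The faces of codimension two have zero capacity. By Caccioppoli's inequality, $D_k\tilde u$ therefore belongs to $W^{1,2}_{\rm loc}$ and is a weak solution across these faces.

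The polyhedron $\widetilde{K'}$ is admissible in the sense of \cite{EF}: near every point, its $n$-dimensional cells are chained together through faces of codimension one. On such a polyhedron, weak solutions of equations of this type are locally H\"older continuous \cite[Chapter 6]{EF}. So $D\tilde u$ is H\"older continuous.

Finally, $\widetilde{K'}\to\R^n$ is a finite covering off finitely many subspaces of codimension two, and segments avoiding these subspaces lift to paths of the same length. Thus $(\tilde u,D\tilde u)$ descends to a H\"older continuous multi-valued map.
\end{proof}

We apply this as follows. Let $S\subset K\times\R^k$ be a hypersurface with a unit normal $\nu$. Suppose that near each of its points, $S$ is the graph of a Lipschitz weak solution of $\cM u=0$, in a direction tangent to all walls through that point. Then $\widetilde S$ is locally a multi-valued $C^{1,\alpha}$ minimal graph. It is two-sided, with normal $\gamma\nu$ on the copy $\gamma S$, because $\nu$ is tangent to the walls.

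The walls $x_i=0$ meet each other orthogonally, so $\widetilde S$ is smooth there. We may therefore take as singular set the $\mathfrak G$-orbit of
\begin{equation}\label{eq:sing}
S\cap\text{roof}\cap\{x_1x_2x_3=0\},
\end{equation}
and remove its preimage from $\widetilde S$. This set has locally finite measure of codimension two in $S$, and all its points are graphical.

\section{Branch points in dimension three}\label{sec:three}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $0$ be a branch point. Choose $r_j\to0$ with $|r_j^{-1}M|\to\bC=\sum q_i|P_i|$. Let $p_i$ be a unit normal to $P_i$, and put $\cN=\cN(\bC)$. We first prove that
\begin{equation}\label{eq:gauss}
\dist(\nu(X),\cN)\to0\quad\text{as }X\to0 .
\end{equation}
For $n=2$ this follows from Theorem \ref{thm:tilt}. So let $n=3$.

\smallskip\noindent\emph{Claim. Suppose that $\rho_j\to0$ and that $|\rho_j^{-1}M|$ converges to a varifold supported in $\bigcup P_i$. Then, for all $0<a<b$, $\dist(\nu,\cN)\to0$ uniformly on $M\cap\{a\rho_j\le|X|\le b\rho_j\}$.}

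Indeed, every $X_0\neq0$ is the center of a ball that meets only those $P_i$ which contain $X_0$. Their normals lie in the three-dimensional space $X_0^\perp$. So Theorem \ref{thm:tilt} applies in this ball, and finitely many smaller balls cover the annulus. This proves the claim.

\smallskip
Suppose that \eqref{eq:gauss} fails. Then for some small $\delta>0$ the numbers
\[
\rho_j=\sup\{|X|:\ X\in M\cap B_{2r_j},\ \dist(\nu(X),\cN)\geq\delta\}
\]
are positive. By the claim, $\rho_j/r_j\to0$. After passing to a subsequence, $|\rho_j^{-1}M|$ converges to a tangent cone $\bC'$.

The function $\omega=1-\max_i|\nu\cdot p_i|\geq0$ depends continuously on the tangent plane. On $M\cap\{\rho_j<|X|<2r_j\}$ it is smooth, and $\Delta\omega=(1-\omega)|A|^2\geq0$. Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,\frac54]$ and $\zeta=1$ on $[\frac74,\infty)$. Put
\[
\phi_j=\zeta(|X|/\rho_j)\,\big(1-\zeta(|X|/r_j)\big)\,|X|^{-1}.
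\]
Then $\int_M\omega\Delta\phi_j\geq0$. We split this integral into three parts.
\begin{itemize}
\item On $\{2\rho_j\le|X|\le r_j\}$ we have $\Delta\phi_j=-3(X\cdot\nu)^2|X|^{-5}\le0$.
\item The integral over $\{|X|\geq r_j\}$ is scale invariant. It tends to $0$, because $\omega=0$ on the tangent planes of $\bC$.
\item The integral over $\{|X|\le2\rho_j\}$ tends to the corresponding integral on the cone $\bC'$. With $\Phi(t)=\zeta(t)/t$, this equals the integral of $\omega$ over the link of $\bC'$, multiplied by $\int_0^2(t^2\Phi')'\,dt=-1$.
\end{itemize}
Hence $\omega=0$ almost everywhere on $\bC'$. So almost every tangent plane of $\bC'$ is one of the $P_i$. The tangent plane of a cone at $X$ contains $X$, and therefore $\bC'$ is supported in $\bigcup P_i$. The claim now contradicts the definition of $\rho_j$. This proves \eqref{eq:gauss}.

By \eqref{eq:gauss}, in a small ball the normal on each component of $M$ stays close to one element of $\cN$. Let $M^i$ be the union of the components on which it is close to $\pm p_i$. Then $M^i$ is a branched stable minimal hypersurface with tangent cone $q_i|P_i|$ at $0$. Theorem \ref{thm:oneplane} applies to each $M^i$.
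\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schoen}]
Suppose that $G$ exists. The Gauss map of a minimal hypersurface is harmonic, so
\[
\Delta g+|A|^2g=\operatorname{tr}\big(A(\nabla^2G+G\,\mathrm{Id})A\big).
\]
Apply this at a point of the product of a catenoid in $\R^4$ with $\R^{n-3}$. After rotating and scaling the catenoid, we obtain
\begin{equation}\label{eq:cat}
4\nabla^2G(\tau_1,\tau_1)+\nabla^2G(\tau_2,\tau_2)+\nabla^2G(\tau_3,\tau_3)+6G\geq0
\end{equation}
at every point of $\Sp^3\setminus\cN$, for every orthonormal frame $\tau_1,\tau_2,\tau_3$ of $\Sp^3$.

Let $G|_{\Sp^3}$ attain its maximum at $\theta_0$. Choose $p\in\cN$ at distance less than $\frac16$ from $\theta_0$, and let $d$ be the geodesic distance from $p$. The function $Gd^{-1/3}$ tends to $0$ at $p$, and it is larger at $\theta_0$ than anywhere on $\{d=\frac16\}$. So it has a positive maximum $\kappa$ at a point with $0<d<\frac16$. There $G=\kappa d^{1/3}$ and $\nabla^2G\le\kappa\nabla^2d^{1/3}$. With $\tau_1=\nabla d$, the left side of \eqref{eq:cat} is at most
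\[
\kappa d^{-5/3}\big(-\tfrac89+\tfrac23\,d\cot d+6d^2\big)\le\kappa d^{-5/3}\big(-\tfrac29+\tfrac16\big)<0 .
\]
This is a contradiction.
\end{proof}

\section{A stable hypersurface with \texorpdfstring{$24$}{24} ends}\label{sec:ends}

Both constructions use the profile
\[
V(t)=\frac1{10}+\frac1t+\frac1{10\,t^5},\qquad t>0 .
\]

\begin{lemma}\label{lem:profile}
We have $V'<0$ and $V''+\frac2tV'+\frac2t(V')^3\le0$. Moreover $t+VV'<0$ whenever $V(t)\geq t$.
\end{lemma}

\begin{proof}
We have $V''+\frac2tV'=2t^{-7}$ and $V'\le-t^{-2}$, which gives the first two assertions. If $V(t)\geq t$, then $t<\frac65$, because $V(\frac65)<1$. Hence
\[
-tV'-V=\frac{4-t^5}{10\,t^5}>0,
\]
and so $-VV'>V^2/t\geq t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
\emph{Step 1: a radial graph.} Let $\Omega=K\cap\Sp^3$, and write $\theta_y=\theta\cdot e_y$ for $\theta\in\Sp^3$. The radial graph $\{e^{u(\theta)}\theta\}$ has area $\int e^{3u}W$. Its mean curvature has the sign of $\cM_3u$. Its outward normal $\nu=(\theta-\nabla u)/W$ satisfies $\nu\cdot\bn=-\partial_\bn u/W$ on the walls.

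The hypersurfaces $y=\frac1{10}$ and $y=V(r)$ are radial graphs over $\Omega\cap\{\theta_y>0\}$. Call the corresponding functions $\underline u$ and $\overline u$. They are smooth functions of $\theta_y\in(0,1)$, and $\underline u<\overline u$. By Lemma \ref{lem:profile} and \eqref{eq:roof},
\[
\cM_3\underline u=0\geq\cM_3\overline u,\qquad\partial_\bn\underline u\le0\le\partial_\bn\overline u .
\]

Fix $\tau\in(0,\frac14)$. Modify $\underline u$ and $\overline u$ on $\{\theta_y<\tau\}$ so that they become smooth functions of $\theta_y$ on all of $\Omega$, still with $\underline u<\overline u$. The roof lies in $\{\theta_y\geq1/\sqrt2\}$, so the boundary inequalities persist. Put
\[
g=\tfrac12(\underline u+\overline u),\qquad\lambda=\delta+\Lambda\zeta(\theta_y),
\]
where $\zeta\geq0$ is smooth, $\zeta=1$ on $(-\infty,\tau]$ and $\zeta=0$ on $[2\tau,\infty)$. If $\Lambda=\Lambda(\tau)$ is large, then for every $\delta>0$ the modified functions are a subsolution and a supersolution of $\cM_3u=\lambda(u-g)$. Proposition \ref{prop:neumann} gives a solution between them.

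Let $\delta\to0$ and then $\tau\to0$. By Proposition \ref{prop:neumann}(ii) and interior estimates, a subsequence converges to a locally Lipschitz weak solution $u$ of $\cM_3u=0$ in $\Omega\cap\{\theta_y>0\}$, with $\underline u\le u\le\overline u$. Its radial graph $S$ is connected, is closed in $K$, and satisfies
\begin{equation}\label{eq:trap}
\tfrac1{10}\le y\le V(r)\quad\text{on }S .
\end{equation}

\smallskip\noindent\emph{Step 2: regularity.} The dilates of $S$ foliate $K\cap\{y>0\}$. Their unit normals form a weakly divergence-free vector field with zero normal trace on the walls. So $S$ minimizes area in this set, with free boundary on the walls.

Let $X_0\in S$. The vector $X_0$ is tangent to every wall through $X_0$. The Lipschitz function $\log|X|-u(X/|X|)$ has radial derivative $1/|X|$, so near $X_0$ the hypersurface $S$ is a Lipschitz graph in the direction $X_0$. By minimality, the graph function is a weak solution. Hence Lemma \ref{lem:unfold} applies to $\widetilde S$.

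Let $M$ be $\widetilde S$ with the singular set removed, as in \eqref{eq:sing}. It is connected, because $S$ is connected and meets all four walls. By \eqref{eq:trap}, the intersection of $S$ with the roof is compact. This proves (i).

The function $X\cdot\nu=|X|/W$ is $\mathfrak G$-invariant, so it is a positive Jacobi field on $M$. Hence $M$ is stable.

\smallskip\noindent\emph{Step 3: the ends.} Reflect $S$ evenly in the walls $x_i=0$. Projection onto $\{y\geq\frac1{20}\}$ does not increase area. So the reflected hypersurface is area-minimizing in $B_{|x|/4}(x)\times\R$ for all large $|x|$. By \eqref{eq:trap} and De Giorgi's theorem, outside a compact set it is a graph of height $\frac1{10}+O(r^{-1})$ with gradient tending to zero. Outside a compact set, $M$ consists of the $192/8=24$ copies of this graph. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sheet}]
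On the roof we have $\nu\cdot\bn=0$, while $e_y\cdot\bn=\frac12$. So $|\nu-e_y|\geq\frac12$ there. At infinity on $S$, $\nu$ tends to $e_y$. Hence $|\nu-e_y|=\frac12$ at some point $X$ of $M$. Distinct elements of $\cR$ are at distance at least $1$, so $\dist(\nu(X),\cR)\geq\frac12$. Take $M_j=j^{-1}M\times\R^{n-3}$ and $X_j=X/j$.
\end{proof}

\section{A non-graphical branch point}\label{sec:point}

It suffices to prove Theorem \ref{thm:main}(ii) for $n=4$, since we can then take the product with $\R^{n-4}$. We construct a free boundary hypersurface $\Sigma\subset K\times\R$ and unfold it.

\subsection{The setting}

Let $\mathcal C=\{|x|\le1\}\times\R/2\pi\mathbb Z$, with points $\xi=(x,s)$. Let $d(\xi)$ be the distance from $\xi$ to $\{0\}\times\pi\mathbb Z$. Call a function on $\mathcal C$ \emph{symmetric} if it is invariant under signed permutations of $x$, even in $s$, and odd under $s\mapsto\pi-s$. Put
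\[
\|F\|_{k,\beta}=\sup_\xi\ d(\xi)^{-\beta}\,\big\|F(\xi+d(\xi)\,\cdot\,)\big\|_{C^{k,1/2}},
\]
where the H\"older norm is taken over the part of $B_{1/2}$ on which the function is defined. The following lemma is proved in Appendix \ref{app:linear}.

\begin{lemma}\label{lem:linear}
There is a linear integral operator $\mathcal G$ on symmetric functions such that $\mathcal GF$ is symmetric,
\[
\Delta\mathcal GF=F,\qquad\|\mathcal GF\|_{2,5/2}\le C\|F\|_{0,1/2}.
\]
Suppose in addition that $|F|\le d^{1/2}$ and that $F$ is supported in $\{r\le2\eta|\sin s|\}$, where $\eta\le\frac1{20}$. Then
\[
|\mathcal GF|\le C\eta^3d^{5/2}\quad\text{on }\{r\geq\tfrac15|\sin s|\}.
\]
\end{lemma}

The background function is
\[
\varphi=1-\cos s\,\frac{\sinh r}{r}.
\]
It is harmonic, $\varphi-1$ is symmetric, and $\varphi=\frac12(s^2-\frac13r^2)+O(d^4)$ near the origin. Moreover
\begin{equation}\label{eq:phi}
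\tfrac25s^2-\tfrac15r^2\le\varphi\le\tfrac12s^2\quad(0\le s\le\tfrac\pi2),\qquad\qquad\varphi_s\geq\tfrac25s\quad(0\le s\le2).
\end{equation}

We shall choose a small $\eta$, then a large $\Lambda$, and finally a small $\eps$. We put $\mu=\eps^{3/2}$. Until the end of Section \ref{sec:fixed}, constants $C$ do not depend on $\eta,\Lambda,\eps$, provided that $\eps$ is small in terms of $\eta$ and $\Lambda$. Let
\[
\mathcal X=\Big\{w\text{ symmetric}:\ \|w\|_{2,5/2}\le\Lambda\mu,\quad|w|\le\mu d^{5/2}\text{ on }\{r\geq\tfrac15|\sin s|\}\Big\}.
\]
This set is convex, and it is compact in the uniform topology. For $w\in\mathcal X$ we always write $v=\eps\varphi+w$. Note that $v(x,\frac\pi2)=\eps$.

\subsection{Barriers}

On the cone $\Gamma=\{0<s\le2,\ r\le s/2\}$ put $h=s^{5/2}-r^2s^{1/2}$. Then
\[
\tfrac34s^{5/2}\le h\le s^{5/2},\qquad\Delta h\le-2s^{1/2}.
\]
Let $P=\eps\varphi+3\mu h$ and $\ell(s)=10P(0,s)$. Then $\ell$ is comparable to $\eps s^2$, with $0<\ell'\le C\eps s$ and $|\ell''|\le C\eps$. For an absolute constant $b$ to be chosen, define
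\[
\underline v=\eps\varphi-3\mu h,\qquad\overline v=P+N-b\eps\ell r,\qquad N=\frac{\ell^2}r+\frac{\ell^6}{10\,r^5}.
\]
For small $\eps$, both functions are strictly increasing in $s$ on $\Gamma\cap\{r>0\}$, and
\begin{equation}\label{eq:order}
\eps\varphi+2\mu h+N\le\overline v\le\eps\varphi+3\mu h+N .
\end{equation}

\begin{lemma}\label{lem:barrier}
Consider the parts of the graphs $y=\underline v$ and $y=\overline v$ over $\Gamma$ which lie in $K\times\R$. The first has $\cM\underline v\geq0$, and $\nu\cdot\bn\geq0$ on the roof. The second has $\cM\overline v\le0$, and $\nu\cdot\bn\le0$ on the roof. On the second we also have $r\geq\ell/2$ and $y\le C\eps s^2$.
\end{lemma}

\begin{proof}
For a function $z(r,s)$,
\begin{equation}\label{eq:radial}
W^3\cM z=\Delta z+\frac2rz_r^3+z_s^2z_{rr}-2z_rz_sz_{rs}+z_r^2z_{ss}+\frac2rz_rz_s^2 .
\end{equation}
Hence $W^3\cM\underline v\geq6\mu s^{1/2}-C\eps^3s^2>0$. The inequality on the roof holds because $|D\underline v|$ is small.

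Now let $z=\overline v$. In $K\times\R$ we have $\ell^2/r\le z\le\sqrt3\,r$. This gives $r\geq\ell/2$, and then $z\le C\ell$. For $\ell/2\le r\le s/2$ and $b\eps\le1$, direct differentiation gives
\begin{gather*}
|P_r|\le C\eps r,\qquad N_r^2+z_r^2\le C\frac\ell r,\qquad z_s^2\le C\eps\ell,\qquad|z_{rr}|\le\frac Cr,\\
|z_{rs}|\le C\frac{\eps s}r,\qquad|z_{ss}|\le C\eps,\qquad|N_{ss}|\le C\frac{\eps\ell}r,
\end{gather*}
with $C$ independent of $b$. Since $\eps^2s^2\le C\eps\ell$, each of the last four terms of \eqref{eq:radial} is at most $C\eps\ell/r$. Since $z_r\le N_r+P_r$, we also have
\[
\frac2rz_r^3\le\frac2rN_r^3+C\frac{\eps\ell}r .
\]
Next, $N=\ell\,(V(r/\ell)-\frac1{10})$. So Lemma \ref{lem:profile} gives $N_{rr}+\frac2rN_r+\frac2rN_r^3\le0$. Finally, $\Delta(\ell r)=2\ell/r+\ell''r$. Altogether,
\[
W^3\cM z\le-6\mu s^{1/2}+(C-2b)\frac{\eps\ell}r+Cb\eps^2s .
\]
We take $b=C$. The right side is then negative for small $\eps$.

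On the roof we have $\ell/2\le r\le z\le C\ell$. So, with $t=r/\ell$,
\[
z/\ell=V(t)+O(\eps),\qquad z_r=V'(t)+O(\eps),\qquad V(t)\geq t-O(\eps).
\]
By the strict inequality in Lemma \ref{lem:profile}, $r+zz_r<0$ for small $\eps$. The claim follows from \eqref{eq:roof}.
\end{proof}

\subsection{The inner problem}

Let $w\in\mathcal X$. We rewrite the three graphs $y=v$, $y=\overline v$ and $y=\underline v$ as graphs in the $s$-direction over $D$.

Let $(x,y)\in D$ with $r>0$. By \eqref{eq:phi}, all three functions are increasing in $s$ for $2r\le s\le\frac\pi2$, and the two barriers remain so up to $s=2$. All three are smaller than $4\eps r^2\le y$ at $s=2r$. Moreover $v=\eps$ at $s=\frac\pi2$, and both barriers exceed $\eps$ at $s=2$. So the equations
\[
v(x,g)=y,\qquad\overline v(x,\underline u)=y,\qquad\underline v(x,\overline u)=y
\]
define functions $g\in[2r,\frac\pi2]$ and $\underline u,\overline u\in[2r,2]$. The function $g$ extends continuously to $D$. The functions $\underline u,\overline u$ are smooth on $K\cap D\setminus\{0\}$ and tend to $0$ at the origin.

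Passing to the $s$-direction reverses the orientation of the graphs. Hence Lemma \ref{lem:barrier} says that $\underline u$ is a weak subsolution and $\overline u$ a weak supersolution of $\cM u=0$ in $U_D$.

We claim that $\underline u\le g\le\overline u$ on $\partial'U_D$. This is equivalent to $\underline v\le v\le\overline v$ at the point $(x,g(x,y))$. On the top face $y=\eps$ we have $g=\frac\pi2$ and $w=0$, so the claim holds. On the paraboloid $y=4\eps r^2$, \eqref{eq:phi} gives $r\geq g/4$. By the definition of $\mathcal X$, we then have $|w|\le\mu d^{5/2}\le2\mu h$ at $(x,g)$. The claim follows from \eqref{eq:order}.

Let $u$ be the solution given by Proposition \ref{prop:dirichlet} for the data $g$. Then $\underline u\le u\le\overline u$ and $u\le\frac\pi2$. In other words,
\begin{equation}\label{eq:trap2}
\underline v(x,s)\le y\le\overline v(x,s)\quad\text{on the graph }s=u(x,y).
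\end{equation}
By uniqueness, $u$ is invariant under permutations of $x$.

We extend $u$ evenly across the walls $x_i=0$. Off the roof, we also extend it across $\{y=\eps\}$ by Schwarz reflection: $u(x,2\eps-y)=\pi-u(x,y)$. Let $\Sigma_u$ be the graph of the extended function.

\begin{lemma}\label{lem:inner}
Over $\{\eta\sin s\le r\le4\eta\sin s,\ 0<s<\pi\}$, the hypersurface $\Sigma_u$ is a smooth graph $y=\eps\varphi+\hat w(x,s)$. The function $\hat w$ extends to a symmetric function, and
\[
|D^k\hat w|\le C\mu d^{5/2}(\eta d)^{-k}\qquad(0\le k\le3).
\]
\end{lemma}

\begin{proof}
Let $(x_0,s_0)$ be a point of this region with $s_0\le\frac\pi2$. Let $B$ be the ball in $(x,s)$-space with center $(x_0,s_0)$ and radius $r_0/2$, where $r_0=|x_0|$. On $B$ we have $N\le C\eps^2s_0^3/\eta\le\mu s_0^{5/2}$. So by \eqref{eq:trap2}, the part of $\Sigma_u$ over $B$ satisfies
\begin{equation}\label{eq:height}
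|y-\eps\varphi|\le C\mu s_0^{5/2}.
\end{equation}

This part belongs to the graph of $u$ over the convex set
\[
\big\{|x-x_0|<r_0/2,\quad4\eps r^2<y<\min(2\eps-4\eps r^2,\ r_0/4)\big\},
\]
which does not meet the roof or its reflections. By \eqref{eq:height}, it stays away from the upper and lower boundaries of that set. Minimal graphs over convex sets are area-minimizing. So this part is an area-minimizing boundary in $B\times\R$, and by \eqref{eq:trap2} it separates the two ends of the cylinder.

It lies in a slab of width $C\eps s_0r_0$. By De Giorgi's theorem it is a graph $y=\hat v$ near $(x_0,s_0)$, with $|D^k\hat v|\le C_k\eps s_0r_0^{1-k}$ for $k\geq1$. The function $\hat w=\hat v-\eps\varphi$ satisfies $\Delta\hat w=\Delta\hat v-\cM\hat v$. The right side is $O(\eps^3s_0^3/r_0)$, with the corresponding bounds on its derivatives. Interior estimates and \eqref{eq:height} now give the bounds on $\hat w$. The symmetries of $\hat w$ follow from those of $u$.
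\end{proof}

\subsection{The fixed point}\label{sec:fixed}

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ near $(-\infty,1]$ and $\chi=1$ near $[2,\infty)$. On $\{r\le4\eta|\sin s|\}$ put
\[
\tilde v=\eps\varphi+\chi\Big(\frac r{\eta|\sin s|}\Big)\hat w,\qquad f=\cM\tilde v .
\]
In other words, we cut the neck out of $\Sigma_u$ and fill the hole with the background graph. The function $f$ is symmetric and vanishes for $r\geq2\eta|\sin s|$. We extend it by zero to $\mathcal C$. By Lemma \ref{lem:inner},
\[
|f|\le C\mu\eta^{-2}d^{1/2},\qquad\|f\|_{0,1/2}\le C\mu\eta^{-3}.
\]
The function $\Delta v-\cM v$ is symmetric, and it is of cubic order in the derivatives of $v$. So $\|\Delta v-\cM v\|_{0,1/2}\le C\eps^3$. Define
\[
\mathcal Tw=\mathcal G\,(\Delta v-\cM v+f).
\]
By Lemma \ref{lem:linear},
\[
\|\mathcal Tw\|_{2,5/2}\le C\mu\eta^{-3},\qquad|\mathcal Tw|\le C(\eta\mu+\eps^3)\,d^{5/2}\quad\text{on }\{r\geq\tfrac15|\sin s|\}.
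\]
Choose $\eta\le\frac1{100}$ with $C\eta\le\frac12$. Then put $\Lambda=C\eta^{-3}$, and take $\eps$ small. With these choices $\mathcal T$ maps $\mathcal X$ to itself.

The map $\mathcal T$ is continuous. Indeed, if $w_j\to w$ in $\mathcal X$, then $g_j\to g$ uniformly, and so $u_j\to u$ uniformly by Proposition \ref{prop:dirichlet}. By Lemma \ref{lem:inner}, $f_j\to f$ pointwise. Also $w_j\to w$ locally in $C^2$ on $\{d>0\}$. Dominated convergence gives $\mathcal Tw_j\to\mathcal Tw$.

By Schauder's theorem, $\mathcal T$ has a fixed point $w$, which we now fix. Since $\Delta w=\Delta v$, it satisfies
\begin{equation}\label{eq:fixed}
\cM v=f\quad\text{on }\{d>0\}.
\end{equation}

\begin{lemma}\label{lem:match}
We have $w=\hat w$ on $\{2\eta|\sin s|\le r\le4\eta|\sin s|\}$.
\end{lemma}

\begin{proof}
In $\{0\le s\le\frac\pi2\}$, let $\Sigma'$ be the closure of the union of the graph of $\tilde v$ and the part of $\Sigma_u$ on which $r\geq2\eta\sin s$. The latter part avoids the roof, because $r\le y\le C\eps s^2$ on the roof by Lemma \ref{lem:barrier} and \eqref{eq:trap2}.

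So $\Sigma'$ is a compact hypersurface, smooth in its interior. It is minimal where $r\geq2\eta\sin s$, and elsewhere it is a graph with mean curvature $f(x,s)$. Its boundary consists of the origin, points with $s=\frac\pi2$ and $y=\eps$, and points over $\partial D$ with $s=g$. All of these lie on the graph of $v$.

Suppose that $y-v(x,s)$ has a positive maximum on $\Sigma'$. At a maximum point, $\Sigma'$ is tangent to a translate of the graph of $v$. By \eqref{eq:fixed}, both are locally graphs solving $\cM z=f$. By the strong maximum principle they coincide near that point. So the set of maximum points projects onto a nonempty subset of $(x,s)$-space that is both open and compact, which is impossible. A negative minimum is excluded in the same way. Hence $\Sigma'$ is contained in the graph of $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}

From now on constants may depend on $\eps$ and $\eta$, and we work in a small ball about $0\in\R^5$. Define $\Sigma\subset K\times\R$ by
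\[
\Sigma=\{y=v(x,s),\ r\geq3\eta|\sin s|\}\ \cup\ \{|s|=u(x,y),\ r\le3\eta|\sin s|\}.
\]
The first piece is minimal by \eqref{eq:fixed}, and it does not meet the roof. By Lemma \ref{lem:match}, the two pieces fit together smoothly. Orient $\Sigma$ by the upward normal on the first piece.

Away from the origin, Lemma \ref{lem:unfold} applies to $\widetilde\Sigma$. Let $M$ be the resulting two-sided minimal immersion. Its singular set consists of the origin and the orbit of \eqref{eq:sing}, and every singular point other than the origin is a graphical branch point. By Lemma \ref{lem:barrier} and \eqref{eq:trap2},
\begin{equation}\label{eq:quad}
|y|\le C(r^2+s^2)\ \text{ on }\Sigma,\qquad0<y\le Cu^2\ \text{ on the second piece}.
\end{equation}

By symmetry it suffices to consider $s>0$ below. On $\Sigma\cap\{r\le s/2\}$ the function $\psi=|\nu\cdot e_s|$ is a positive Jacobi field. Like $s$, it extends by $\mathfrak G$-invariance to the corresponding part of $M$. Since $\|w\|_{2,5/2}<\infty$, as $s\to0$ we have
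\begin{equation}\label{eq:psi}
\psi=(1+o(1))\,\eps s,\qquad s\,\nabla\log\psi=e_s+o(1)\qquad\text{on }\Sigma\cap\{r=s/2\}.
\end{equation}

\smallskip\noindent\emph{Step 1: the singular set has finite measure.} Fix a small $s_0>0$, and consider the part of $M$ that comes from $\Sigma\cap\{0<s<s_0,\ r<s/2\}$. There the function $cs-\psi$ is subharmonic for every constant $c$.

For small $c>0$ it is nonpositive on $\{r=s/2\}$ by \eqref{eq:psi}. It is also nonpositive on $\{s=s_0\}$, because $u$ is locally Lipschitz. Its upper limit at the origin is at most $0$. So $(cs-\psi-\delta)^+$ has compact support for every $\delta>0$, and testing with it shows that it vanishes. Thus $\psi\geq cs$.

On the second piece, $\psi=(1+|Du|^2)^{-1/2}$. With \eqref{eq:quad} we obtain
\begin{equation}\label{eq:slope}
\sqrt{1+|Du|^2}\le C/u\le Cy^{-1/2}.
\end{equation}
The set \eqref{eq:sing} consists of the graphs of $\pm u$ over three two-dimensional faces of $K$. On these faces $y$ is comparable to the distance from the vertex. By \eqref{eq:slope}, $\cH^2(\Sing M)<\infty$.

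\smallskip\noindent\emph{Step 2: the tangent cone.} For $\delta\in(0,1]$ and small $\rho$, \eqref{eq:quad} and \eqref{eq:slope} bound the area of the second piece in $B_\rho\cap\{r\le\delta\rho\}$ by
\[
C\int_{|x|\le\delta\rho}\int_0^{C\rho^2}y^{-1/2}\,dy\,dx\le C\delta^3\rho^4 .
\]
The first piece is a graph of bounded slope, and it satisfies the same bound. So $M$ has finite area. Moreover, no blow-up limit of $\Sigma$ at the origin gives mass to the $s$-axis.

Reflect $\Sigma$ evenly in the walls $x_i=0$. By \eqref{eq:quad}, every blow-up limit of the reflected hypersurface is supported in $\{y=0\}$. It is stationary off the $s$-axis, and it has multiplicity one where $r>3\eta|s|$. By the constancy theorem it equals $|\{y=0\}|$. Summing over the $24$ copies, we find that the unique tangent cone of $|M|$ at $0$ is $\bC_0\times\R$.

\smallskip\noindent\emph{Step 3: stability.} Define a vector field on $\Sigma$ by
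\[
Y=Y_{\rm in}=\nabla\log\psi\ \ \text{ where }r<|s|/2,\qquad Y=Y_{\rm out}=\nabla\log r^{-1/2}\ \ \text{ where }r>|s|/2 .
\]
It extends by $\mathfrak G$-invariance to $M$. In the inner region,
\[
-\Div Y-|Y|^2=-\Delta\psi/\psi=|A|^2 .
\]
In the outer region $\Sigma$ is a minimal graph with bounded curvature, and its slope tends to $0$ at the origin. Hence, near the origin,
\[
-\Div Y-|Y|^2=-r^{1/2}\Delta r^{-1/2}=\big(\tfrac14+o(1)\big)r^{-2}\geq|A|^2 .
\]
On the interface $I=\{r=s/2\}$, the conormal pointing out of the inner region is
\[
\sigma=\frac{2x/r-e_s}{\sqrt5}+o(1).
\]
By \eqref{eq:psi},
\[
Y_{\rm in}\cdot\sigma=-\frac{1+o(1)}{\sqrt5\,s},\qquad Y_{\rm out}\cdot\sigma=-\frac{2+o(1)}{\sqrt5\,s}.
\]
So $(Y_{\rm in}-Y_{\rm out})\cdot\sigma>0$ near the origin. For $\phi\in C^1_c(M)$ supported in a small ball, it follows that
\begin{align*}
\int_M|\nabla\phi|^2&\geq\int_M\big(Y\cdot\nabla(\phi^2)-|Y|^2\phi^2\big)\\
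&=\int_M\big(-\Div Y-|Y|^2\big)\phi^2+\int_I(Y_{\rm in}-Y_{\rm out})\cdot\sigma\,\phi^2\ \geq\int_M|A|^2\phi^2 .
\end{align*}
Thus $M$ is a branched stable minimal hypersurface in a ball about the origin.

\smallskip\noindent\emph{Step 4: the normals.} For small $y_0>0$, follow the graph of $u$ over the ray $\{(t,t,t,y_0)\}$, starting on the roof and ending at the first point with $r=3\eta\sin s$. This is a path in $\Sigma$, and it shrinks to the origin as $y_0\to0$.

At its initial point $\nu\cdot\bn=0$, so $|\nu-e_y|\geq\frac12$. At its endpoint $\nu=e_y+o(1)$. Hence every neighborhood of the origin contains a point of $M$ with $|\nu-e_y|=\frac12$. At such a point $\dist(\nu,\cR)\geq\frac12$. This completes the proof.\qed

\appendix

\section{The Neumann problems}\label{app:neumann}

\begin{proof}[Proof of Proposition \ref{prop:neumann}]
Let $\Omega_j\supset\Omega$ be smooth, strictly convex domains converging to $\Omega$. We first derive estimates for smooth solutions of
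\begin{equation}\label{eq:smooth}
\cM_cu=H\ \text{ in }\Omega_j,\qquad\partial_\bn u=0\ \text{ on }\partial\Omega_j .
\end{equation}
At an extremum of $u$ the gradient vanishes, even on the boundary, and the Hessian has a sign. Hence
\[
\min g-c/\min\lambda\le u\le\max g .
\]

Put $\psi=1/W$. On the graph of $u$, in the product of the base with $\R$, let $\mathcal L=\Delta'+c\langle\nabla'u,\nabla'\,\cdot\,\rangle$, where primes refer to the induced metric. The mean curvature of the graph is $c\psi+H$, and the ambient Ricci curvature is nonnegative. So the Jacobi equation for vertical translations gives
\begin{equation}\label{eq:jacobi}
\mathcal L\psi\le-\langle\nabla'H,\nabla'u\rangle\le\psi^2\big(|\nabla_XH|\,|\nabla u|-\lambda|\nabla u|^2\big).
\end{equation}

Differentiating the boundary condition and using strict convexity, we find $\partial_\bn W<0$ at boundary points where $\nabla u\neq0$. So a minimum of $\psi$ with $\nabla u\neq0$ is interior, and \eqref{eq:jacobi} gives
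\[
|\nabla u|\le\sup|\nabla_XH|/\min\lambda .
\]
These bounds do not depend on $j$. They persist when $(c,g)$ is replaced by $(tc,tg)$ with $0\le t\le1$. Together with the standard H\"older estimates for the gradient \cite[Chapter 10]{LU} and the continuity method, they give a solution of \eqref{eq:smooth}. As $j\to\infty$, a subsequence converges uniformly, and smoothly in the interior of $\Omega$, to a Lipschitz weak solution.

To prove (i), let $u_1$ be a Lipschitz weak subsolution and $u_2$ a Lipschitz weak supersolution. Put $z=(u_1-u_2)^+$. Subtract the two inequalities and test with $z^k$. For some $\kappa>0$ depending on the Lipschitz constants,
\[
\int_\Omega\big(\kappa kz^{k-1}|\nabla z|^2-cz^k|\nabla z|+\lambda z^{k+1}\big)\le0 .
\]
For large $k$ this forces $z=0$.

For (ii) we use Korevaar's method \cite{K} on $\Omega_j$. Let $d$ be the distance from $X_0$, and put
\[
\phi=\frac{u-m}{4m}+1-\frac{d^2}{\rho^2},\qquad\zeta=e^{k\phi}-1 .
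\]
Then $\phi\le1$ on the ball, $\phi(X_0)\geq\frac12$, and $\phi\le0$ on $\{d=\rho\}$. By convexity, $\partial_\bn\phi\le0$ on $\partial\Omega_j$. Consider a point where $\zeta W$ attains its maximum over $\overline\Omega_j\cap\overline B_\rho(X_0)$.

If $\nabla u\neq0$ at this point, it is an interior point, since $\partial_\bn(\zeta W)<0$ otherwise. Then \eqref{eq:jacobi} gives $\mathcal L\zeta/\zeta\le\mathcal L\psi/\psi\le1$. The mean curvature of the graph is bounded, so $|\mathcal L\phi|\le C(m,\rho)$. Therefore
\[
k^2|\nabla'\phi|^2\le1+C(m,\rho)\,k .
\]
On the other hand,
\[
|\nabla'\phi|\geq\langle\nabla'\phi,\nabla'u\rangle\geq\frac{1-\psi^2}{4m}-\frac{2\psi}\rho .
\]
For a large $k=k(m,\rho)$, these inequalities bound $W$ at the maximum point by $C(m,\rho)$. The same bound is trivial if $\nabla u=0$ there. Hence $W(X_0)\le C(m,\rho)$. Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dirichlet}]
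We begin with the comparison statement. The intersection of $\partial D$ with the roof is a compact $\cH^3$-null set. So there are cutoff functions $\chi_j$ which vanish near this set, tend to $1$ elsewhere, and satisfy $\int|D\chi_j|\to0$. For $\delta>0$ put $z=\min((u_1-u_2-\delta)^+,1)$, and test with $\chi_jz$. The fields $Du_i/W_i$ are bounded, so in the limit
\[
\int_{U_D}\Big(\frac{Du_1}{W_1}-\frac{Du_2}{W_2}\Big)\cdot Dz\le0 .
\]
By strict convexity of the area integrand, $z$ is constant. It vanishes near $\partial'U_D$, so $z=0$.

For existence, suppose first that $g$ is smooth on $\R^4$. Let $\Omega$ be the intersection of $K$ with a large cube. Let $\zeta\geq0$ be a smooth function vanishing exactly on $D$. Let $u_k$ be the solution given by Proposition \ref{prop:neumann} with $\lambda_k=k^{-1}+k\zeta$. Then $|u_k|\le\max_\Omega|g|$. By part (ii) of that proposition, a subsequence converges locally uniformly in $U_D$ to a weak solution $u$.

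By convexity, $u_k$ minimizes $\int_\Omega\big(W+\frac12\lambda_k(u-g)^2\big)$. Comparing with functions that equal $g$ outside $D$, we see that $u_k\to g$ outside $D$. We also see that $u$, extended by $g$, minimizes area among the $BV$ functions on $\Omega$ that equal $g$ outside $D$.

Near a point of $\partial'U_D$ we reflect evenly in the walls $x_i=0$. The function $u$ then solves the relaxed Dirichlet problem in a convex set. Such a solution attains continuous boundary data continuously \cite[Theorem 15.9]{G}.

The case of continuous $g$ follows by uniform approximation, using the comparison statement. The local gradient bounds pass to the limit, since they depend only on $\max|g|$.
\end{proof}

\section{A weighted estimate for the Laplacian}\label{app:linear}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Let $\mathcal K(\xi,\xi')$ be the kernel which inverts $\Delta$ on $\mathcal C$ with Dirichlet boundary conditions. It satisfies $|D_\xi^k\mathcal K|\le C_k|\xi-\xi'|^{-2-k}$. Let $T(\cdot,\xi')$ be the second order Taylor polynomial of $\mathcal K(\cdot,\xi')$ at the origin. Its coefficients are $O(|\xi'|^{-4})$.

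If $|F|\le Cd^{1/2}$, the integral $p=\int T(\cdot,\xi')F(\xi')\,d\xi'$ converges and defines a harmonic polynomial. Since $F$ is symmetric, $p$ is a linear combination of $1$ and $s^2-\frac13r^2$. The functions
\[
\cos(ks)\,\frac{\sinh(kr)}{kr}=1-\frac{k^2}2\Big(s^2-\frac{r^2}3\Big)+O(|\xi|^4),\qquad k=1,3,
\]
are harmonic and symmetric. So a unique linear combination $p^*$ of them has second order Taylor polynomial $p$. Define
\[
\mathcal GF=\int\mathcal K(\cdot,\xi')F(\xi')\,d\xi'-p^* .
\]
This function is symmetric, and $\Delta\mathcal GF=F$.

By symmetry it suffices to estimate it for $|s|\le\frac\pi2$, where $d(\xi)=|\xi|$. Taylor's theorem gives
\[
|\mathcal GF(\xi)|\le C\int_{|\xi'|\le2|\xi|}\Big(\frac1{|\xi-\xi'|^2}+\frac{|\xi|^2}{|\xi'|^4}\Big)|F|\,d\xi'+C\int_{|\xi'|\geq2|\xi|}\frac{|\xi|^3}{|\xi'|^5}\,|F|\,d\xi' .
\]
If $|F|\le d^{1/2}$, summing over dyadic shells bounds the right side by $C|\xi|^{5/2}$. The estimate for $\|\mathcal GF\|_{2,5/2}$ then follows from the Schauder estimates.

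Finally, let $F$ be supported in $\{r\le2\eta|\sin s|\}$. Its support occupies a fraction at most $C\eta^3$ of each dyadic shell. If $\xi$ satisfies $r\geq\frac15|\sin s|$, then $|\xi-\xi'|\geq|\xi|/C$ on the support of $F$. The same summation now gives $|\mathcal GF(\xi)|\le C\eta^3|\xi|^{5/2}$.
\end{proof}

\end{document}
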